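# A linear-algebra proof of the Solymosi–Tao incidence theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Solymosi–Tao bound for incidences between points and pairwise transverse $k$-dimensional varieties. It uses no polynomial partitioning, no count of connected components, no stratification of singular loci, and no induction on the dimension or the number of points. Beyond Bézout's theorem, it needs only linear algebra and the AM–GM inequality. It also improves the loss $|P|^\varepsilon$ to $(\log|P|)^{2/3}$, with an explicit constant.

## 1. Introduction

The following is the main theorem of [ST]. We translate all tangent spaces to the origin.

**Theorem 1 (Solymosi–Tao).** *Let $k,d\ge0$ be integers with $d\ge 2k$, and let $\varepsilon>0$ and $C_0\ge1$. Let $P$ be a finite set of points and $L$ a finite set of real algebraic varieties in $\mathbb R^d$. Let $\mathcal I\subset P\times L$ be a set of pairs $(p,\ell)$ with $p\in\ell$, which we call incident. Assume:*

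1. *Each $\ell\in L$ is the set of real points of an irreducible complex variety $\ell_{\mathbb C}$ of dimension $k$ and degree at most $C_0$.*
2. *Two distinct varieties are incident to at most $C_0$ common points.*
3. *Two distinct points are incident to at most $C_0$ common varieties.*
4. *If $(p,\ell)\in\mathcal I$, then $p$ is a smooth point of $\ell_{\mathbb C}$ and the real tangent space $T_p\ell=T_p\ell_{\mathbb C}\cap\mathbb R^d$ has dimension $k$.*
5. *If $(p,\ell),(p,\ell')\in\mathcal I$ and $\ell\ne\ell'$, then $T_p\ell\cap T_p\ell'=\{0\}$.*

*Then, for some $A=A(k,\varepsilon,C_0)$,*
$$|\mathcal I|\le A|P|^{2/3+\varepsilon}|L|^{2/3}+\tfrac32|P|+\tfrac32|L|.$$

### Previous work

Solymosi and Tao use the polynomial partitioning of Guth and Katz [GK], which rests on the Borsuk–Ulam theorem. They also need a Milnor–Thom type bound on varieties, degree bounds for singular loci, and three nested inductions. Do and Sheffer [DS] generalized the theorem, again by partitioning and induction. I know of no earlier proof for all $k$ by another method.

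The $\varepsilon$ is known to be unnecessary in low dimensions:

- for real lines, by Szemerédi and Trotter [SzT], and for $k=1$ in general, by Székely's method [Sz];
- for complex lines, by Tóth [To] and Zahl [Za];
- for surfaces in $\mathbb R^4$, under a restriction on $|P|$ relative to $|L|$, by Zahl [Za].

Lewko [Le] recently found a short algebraic proof for lines in a plane over any field, with an extra term in positive characteristic. He reports similar independent work of Miao and Xie.

For $k=2$, Solymosi and Tao remark that their loss can be reduced to $\exp(O(\sqrt{\log|P|}))$. For $k>2$, their constant is an iterated exponential in $1/\varepsilon$.

### What is new

We prove the following stronger statement by an elementary argument.

**Theorem 2.** *Let $k,C_0,m,n$ be positive integers. Let $P$ be a set of $m$ points in $\mathbb C^d$, and let $L$ be a set of $n$ irreducible varieties in $\mathbb C^d$ of dimension $k$ and degree at most $C_0$. For each $\ell\in L$, let $P_\ell\subset P$ be a set of smooth points of $\ell$. Assume:*

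- *(a) two distinct points lie together in at most $C_0$ of the sets $P_\ell$;*
- *(b) $T_p\ell\cap T_p\ell'=\{0\}$ whenever $\ell\neq\ell'$ and $p\in P_\ell\cap P_{\ell'}$.*

*Then, with $K=(3C_0)^k\sqrt{(2k)!}$,*
$$\sum_{\ell\in L}|P_\ell|\le(5K+C_0)\big(mn(1+2\ln m)\big)^{2/3}+m+n .$$

*Theorem 2 implies Theorem 1.* We may assume that $P$ and $L$ are nonempty and, rounding down, that $C_0$ is an integer. If $k=0$, each $\ell_{\mathbb C}$ is a point, so $|\mathcal I|\le|L|$. Otherwise apply Theorem 2 to the varieties $\ell_{\mathbb C}$, with $P_\ell=\{p:(p,\ell)\in\mathcal I\}$. Hypothesis 3 is (a). By hypothesis 4, a real basis of $T_p\ell$ is a complex basis of $T_p\ell_{\mathbb C}$. Real vectors that are independent over $\mathbb R$ are independent over $\mathbb C$, so hypothesis 5 gives (b). Finally, $(1+2\ln m)^{2/3}=O_\varepsilon(m^\varepsilon)$. ∎

### Outline and sources

The *rank* of a finite set is the number of independent conditions it imposes on polynomials of a given degree. There are two lemmas.

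- **Lemma 3.** If a set of $m$ points splits into independent sets of size $h$, then its number of incidences is at most $C_0m^2/h$ plus the sum of its ranks on the varieties.
- **Lemma 4.** If a set has rank at most $h$, then after discarding at most one incidence per point, its rank on each variety is $O(\sqrt h)$.

Together they give the bound $O(m+n\sqrt h+m^2/h)$, and the best $h$ yields $(mn)^{2/3}$. A greedy procedure splits $P$ into $O(\log m)$ sets to which this applies.

The normalization in Lemma 3 is the radial isotropic position of Barthe [Ba] and Forster [Fo]. Bounding ranks by rescaling and summing squares comes from work on Sylvester–Gallai problems [BDWY, DSW, DH]. Here it is applied to polynomials of high degree, where it replaces partitioning.

Lemma 4 adapts the "handicaps" and the counting of vanishing conditions developed for the joints problem by Yu and Zhao [YZ] and by Tidor, Yu and Zhao [TYZ]. Its new ingredient is the potential (2), which selects the handicaps at a fixed degree and gives a bound in terms of the rank of the set rather than its size. Both lemmas are proved in full below.

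## 2. Preliminaries

A polynomial $f$ has *order at least $j$* at $p$ if all its partial derivatives of order less than $j$ vanish at $p$. This is no condition if $j\le0$. Write $[f]_{p,j}$ for the homogeneous part of degree $j$ of $x\mapsto f(p+x)$, with $[f]_{p,j}=0$ for $j<0$.

We need two standard facts about each $\ell\in L$.

**(A)** *If $f$ vanishes on $\ell$ and has order at least $j\ge0$ at $p\in P_\ell$, then $[f]_{p,j}$ vanishes on $T_p\ell$.*

Given $v\in T_p\ell$, take a holomorphic arc $\gamma(z)=p+zv+O(z^2)$ in $\ell$. Then $0=f(\gamma(z))=z^j[f]_{p,j}(v)+O(z^{j+1})$, which proves (A).

**(B)** *For each integer $D\ge1$, the restrictions to $\ell$ of the polynomials of degree less than $D$ form a space of dimension at most $(C_0D)^k$.*

Fix a smooth point $q\in\ell$. Suppose that $\deg f<D$ and $f|_\ell\ne0$. Since $\ell$ is irreducible, $f|_\ell$ vanishes to some finite order $\mu$ at $q$. Cut $\ell$ by $k-1$ generic hyperplanes through $q$. Near $q$ the section is a smooth curve with generic tangent direction, so $f$ vanishes to order exactly $\mu$ on it. By Bézout's theorem [Fu, §8.4], the component $\Gamma$ of the section through $q$ has degree at most $C_0$, and $f$ has at most $\deg\Gamma\cdot\deg f$ zeros on $\Gamma$, counted with multiplicity. Thus $\mu<C_0D$.

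Hence $f|_\ell$ is determined by its Taylor coefficients of order less than $C_0D$ in $k$ local coordinates at $q$. There are at most $(C_0D)^k$ of these, which proves (B).

**Projection.** As in [ST], take a generic linear map $\pi:\mathbb C^d\to\mathbb C^{2k}$. It is injective on $P$ and on each space $T_p\ell+T_p\ell'$ with $p\in P_\ell\cap P_{\ell'}$, including the case $\ell=\ell'$. Replace all points, varieties and tangent spaces by their images, keeping $L$ as an index set. Facts (A) and (B) persist, as one sees by applying them to $f\circ\pi$. We use nothing else about the sets $\ell$, so their images need not be varieties.

From now on we work in $\mathbb C^{2k}$, and (b) says that $T_p\ell\oplus T_p\ell'=\mathbb C^{2k}$.

**Rank.** For an integer $D\geq1$, let $V_D$ be the space of polynomials on $\mathbb C^{2k}$ of degree less than $D$. Then
$$\dim V_D=\binom{D+2k-1}{2k}\ge\frac{D^{2k}}{(2k)!}.$$
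For $S\subset P$, let $r_D(S)=\dim (V_D|_S)$. This is the rank of the evaluation functionals $f\mapsto f(p)$, $p\in S$, in $V_D^*$. Call $S$ *$D$-independent* if $r_D(S)=|S|$. Any set of at most $D$ points is $D$-independent, because each of its points can be separated from the others by a product of at most $D-1$ affine functions.

## 3. Counting incidences by rank

**Lemma 3.** *Let $S\subset P$ be a disjoint union of $D$-independent sets of size $h\ge1$. Let $S_\ell\subset S\cap P_\ell$ for each $\ell\in L$. Then*
$$\sum_\ell|S_\ell|\le\sum_\ell r_D(S_\ell)+\frac{C_0|S|^2}{h}.$$

*Proof.* Assume $S\neq\emptyset$, and let $B_1,\dots,B_b$ be the independent sets, so that $|S|=bh$. Consider all families $u=(u_p)_{p\in S}$ of unit vectors in $\mathbb C^h$ such that
$$\operatorname{rank}\{u_p:p\in S_\ell\}\le r_D(S_\ell)\qquad\text{for every }\ell.$$
They form a compact set $\mathcal U$. Put
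$$\Delta(u)=\prod_{i=1}^b\big|\det(u_p)_{p\in B_i}\big|.$$
Applying a generic linear map $V_D^*\to\mathbb C^h$ to the evaluation functionals, and normalizing, gives a member of $\mathcal U$ with $\Delta>0$. Choose $u\in\mathcal U$ maximizing $\Delta$.

The matrix $M=\frac1b\sum_pu_pu_p^*$ is positive definite and has trace $h$. We claim that it is the identity. Put $w_p=M^{-1/2}u_p$. Then
$$\sum_p|w_p|^2=\operatorname{tr}(M^{-1}\cdot bM)=|S|,$$
so $\prod_p|w_p|\le1$ by AM–GM. The family $(w_p/|w_p|)$ lies in $\mathcal U$. Therefore
$$\Delta(u)\ \ge\ \frac{(\det M)^{-b/2}\,\Delta(u)}{\prod_p|w_p|}\ \ge\ (\det M)^{-b/2}\,\Delta(u).$$
So the eigenvalues of $M$ have product at least $1$ and mean $1$. By the equality case of AM–GM they all equal $1$, proving the claim. It follows that
$$\sum_{p,q\in S}|\langle u_p,u_q\rangle|^2=\operatorname{tr}\big((bM)^2\big)=b^2h=\frac{|S|^2}{h}.\tag{1}$$

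The Gram matrix $G_\ell$ of $(u_p)_{p\in S_\ell}$ has rank at most $r_D(S_\ell)$. So the Hermitian matrix $G_\ell-\mathrm{Id}$ has the eigenvalue $-1$ at least $|S_\ell|-r_D(S_\ell)$ times. Its diagonal is zero, and hence
$$|S_\ell|-r_D(S_\ell)\le\operatorname{tr}\big((G_\ell-\mathrm{Id})^2\big)=\sum_{\substack{p,q\in S_\ell\\p\ne q}}|\langle u_p,u_q\rangle|^2 .$$
Sum over $\ell$. By (a), each ordered pair $(p,q)$ occurs at most $C_0$ times, so (1) finishes the proof. ∎

## 4. Transversality gives a square root

**Lemma 4.** *Let $S\subset P$ and $D\ge1$. There are sets $S_\ell\subset S\cap P_\ell$ such that*
$$\sum_\ell|S\cap P_\ell|\le|S|+\sum_\ell|S_\ell|$$
*and $r_{2D}(S_\ell)\le K\sqrt{r_D(S)}$ for every $\ell$.*

*Proof.* Assume $S\ne\emptyset$, and put $\rho=r_D(S)$ and $N=\dim V_D$. Given a vector $a\in\mathbb Z^S$ of handicaps, define for $t\in\mathbb Z$ and $p\in S$
$$F_t=\{f\in V_D: f\text{ has order at least }t+a_q\text{ at every }q\in S\},$$
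$$U_{p,t}=\{[f]_{p,\,t+a_p}:f\in F_t\},\qquad U_p=\bigoplus_tU_{p,t}\subset V_D.$$

**Step 1. We can choose $a$ so that $\dim U_p\ge N/\rho$ for every $p\in S$.**

Let $Q_t=\{q\in S:t+a_q>0\}$, and set
$$\Psi(a)=\sum_{t\in\mathbb Z}\left(\frac{r_D(Q_t)}{\rho}-\frac{\dim(V_D/F_t)}{N}\right).\tag{2}$$
For very negative $t$ both fractions are $0$, and for very positive $t$ both are $1$. So the sum is finite, and it is unchanged when the same integer is added to every $a_q$.

Normalize so that $\max_q a_q=0$. The terms with $t\le0$ vanish. The terms with $t\ge D$ are at most $0$, because $F_t=0$. Every term is at most $1$. Thus $\Psi\le D$. Since $\rho N\Psi$ is an integer, $\Psi$ attains its maximum. Among the maximizers with all $a_q\le0$, choose one with $\sum_qa_q$ largest.

Fix $p\in S$, and let $a'$ be obtained from $a$ by raising $a_p$ by $1$. This replaces each $F_t$ by the kernel of the surjection $F_t\to U_{p,t}$. It changes $Q_t$ only for $t=-a_p$, where the set $Q=\{q:a_q>a_p\}$ gains the point $p$. Hence
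$$0\ \ge\ \Psi(a')-\Psi(a)=\frac{r_D(Q\cup\{p\})-r_D(Q)}{\rho}-\frac{\dim U_p}{N}.\tag{3}$$
It therefore suffices to show that $r_D(Q\cup\{p\})>r_D(Q)$.

Suppose not. Then every polynomial in $V_D$ that vanishes on $Q$ also vanishes at $p$. Considering the constant $1$ shows that $Q\neq\emptyset$, so $a_p<0$. If $f\in F_t$ and $t+a_p\ge0$, then the partial derivatives of $f$ of order $t+a_p$ lie in $V_D$ and vanish on $Q$. They therefore vanish at $p$. Thus $U_p=0$, and (3) gives $\Psi(a')=\Psi(a)$. But $a'$ has nonpositive entries and a larger sum than $a$, a contradiction.

**Step 2. For each $p\in S$, all but at most one of the $\ell$ with $p\in P_\ell$ satisfy**
$$\dim\big(U_p|_{T_p\ell}\big)\ge\sqrt{N/\rho}.\tag{4}$$

A first-order partial derivative $\partial$ maps $F_t$ into $F_{t-1}$, and $\partial[f]_{p,j}=[\partial f]_{p,j-1}$. So $U_p$ is closed under differentiation. By Taylor's formula, it is closed under translation.

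Suppose that $\mathbb C^{2k}=T\oplus T'$. Choose a set $Y\subset T$ of $\dim(U_p|_T)$ points such that every member of $U_p$ vanishing on $Y$ vanishes on $T$. Choose $Y'\subset T'$ in the same way.

Let $u\in U_p$ vanish on $Y+Y'$. For each $y'\in Y'$, the translate $u(\cdot+y')\in U_p$ vanishes on $Y$, hence on $T$. So for each $x\in T$, the translate $u(x+\cdot)$ vanishes on $Y'$, hence on $T'$. Thus $u=0$. This shows that
$$N/\rho\le\dim U_p\le|Y||Y'|=\dim(U_p|_T)\cdot\dim(U_p|_{T'}).$$
By (b), inequality (4) cannot fail for two different $\ell$.

Let $S_\ell$ be the set of $p\in S\cap P_\ell$ for which (4) holds. We have discarded at most one incidence per point, which is the first assertion of the lemma.

**Step 3. For every $\ell$ we have $r_{2D}(S_\ell)\le K\sqrt\rho$.**

Choose a $2D$-independent set $B\subset S_\ell$ of size $r_{2D}(S_\ell)$. For $p\in B$, choose $g_p\in V_{2D}$ equal to $1$ at $p$ and to $0$ on $B\setminus\{p\}$. For $p\in B$ and $t\in\mathbb Z$, choose a subspace $E_{p,t}\subset F_t$ that the map $f\mapsto[f]_{p,\,t+a_p}|_{T_p\ell}$ sends isomorphically onto $U_{p,t}|_{T_p\ell}$.

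Take any $f_{q,s}\in E_{q,s}$, for $q\in B$ and $s\in\mathbb Z$, not all zero. We claim that
$$f=\sum_{q,s}g_qf_{q,s}\in V_{3D}$$
does not vanish identically on $\ell$.

Pick $f_{p,t}\ne0$ with $t$ minimal, and put $j=t+a_p$. Then $j\ge0$, since $E_{p,t}\neq0$. Every nonzero $f_{q,s}$ has order at least $s+a_p\ge j$ at $p$. So every term other than $g_pf_{p,t}$ has order at least $j+1$ at $p$, because either $s>t$ or $g_q(p)=0$. Hence $f$ has order at least $j$ at $p$, and $[f]_{p,j}=[f_{p,t}]_{p,j}$. This form is nonzero on $T_p\ell$ by the choice of $E_{p,t}$, so the claim follows from (A).

Thus the external direct sum of the spaces $E_{p,t}$ embeds in $V_{3D}|_\ell$. By (4) and (B),
$$|B|\sqrt{N/\rho}\le\sum_{p\in B}\sum_t\dim E_{p,t}\le(3C_0D)^k .$$
Since $N\ge D^{2k}/(2k)!$, this gives $|B|\le K\sqrt\rho$. ∎

## 5. Proof of Theorem 2

Write $I(S)=\sum_\ell|S\cap P_\ell|$. If $n>m^2$, then (a) gives
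$$I(P)\le\sum_\ell\left(1+\binom{|P_\ell|}2\right)\le n+C_0m^2\le n+C_0(mn)^{2/3}.$$
So assume $n\le m^2$. Fix an integer $h\ge1$, and let $J=\lfloor\log_2h\rfloor+1$.

Put $R_0=P$. For $j=0,\dots,J-1$, remove $2^{j+1}$-independent sets of size $h$ from $R_j$, one at a time, for as long as possible. Let $Z_j$ be their union, and let $R_{j+1}=R_j\setminus Z_j$.

By construction $r_{2^{j+1}}(R_{j+1})<h$. Also $r_1(R_0)=1$. Since $Z_j\subset R_j$, we have $r_{2^j}(Z_j)\le h$ for every $j$. Apply Lemma 4 to $Z_j$ with $D=2^j$, and then Lemma 3 with $D=2^{j+1}$ to the resulting sets $S_\ell$. This gives
$$I(Z_j)\le|Z_j|+Kn\sqrt h+\frac{C_0|Z_j|^2}{h}.$$

Since $2^J>h$, any $h$ points are $2^J$-independent. So $|R_J|<h$, and every subset of $R_J$ is $2^{J+1}$-independent. Lemma 4 alone, with $D=2^J$, then gives
$$I(R_J)\le|R_J|+Kn\sqrt h.$$
Adding these bounds, we obtain
$$I(P)\le m+(2+\log_2h)\,Kn\sqrt h+\frac{C_0m^2}{h}.\tag{5}$$

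It remains to choose $h$. Let $x=m^2/n\ge1$ and $\lambda=1+\ln x$, so that $1\le\lambda\le x$. Take $h=\lceil(x/\lambda)^{2/3}\rceil$. Then
$$(x/\lambda)^{2/3}\le h\le2(x/\lambda)^{2/3},\qquad 2+\log_2h\le3+\tfrac23\log_2x\le3\lambda .$$
Since $nx^{1/3}=(mn)^{2/3}$, inequality (5) gives
$$I(P)\le m+\big(3\sqrt2\,K+C_0\big)(mn\lambda)^{2/3}.$$
Finally, $3\sqrt2<5$ and $\lambda\le1+2\ln m$. ∎

**Remark.** The logarithm comes only from the number of sets $Z_j$. Solymosi and Tao conjecture that no loss is needed at all, and we do not prove this.
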